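# Exact controllability for the quasilinear wave equation in the presence of trapped rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quasilinear wave equations with a nondegenerate cubic part are locally exactly controllable in geometries where their linearization is not. Neither a convexity condition nor the geometric control condition is assumed. Small, sufficiently smooth states can be joined by small classical solutions with a control in an arbitrary open set, on every closed analytic surface other than the sphere and the projective plane, and on every closed manifold of nonpositive curvature. For plane domains with an analytic metric we obtain boundary controllability whatever the trapped set is. The control launches high-frequency waves along untrapped rays, and their nonlinear interaction produces any prescribed wave on the trapped ones.

**AMS subject classifications.** 93B05, 35L72, 35A27.

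## 1. Introduction and the main results

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge2$, and let $\omega\subset M$ be open and nonempty. Consider the control problem
$$P(u):=u_{tt}-a^{ij}(x,du)\nabla_i\nabla_ju-b(x,du)=f\ \text{ on }(0,T)\times M,\qquad f=0\ \text{ outside }\omega. \tag{1.1}$$
Control from the boundary of a domain $\Omega$ corresponds to $\omega=M\setminus\overline\Omega$. The coefficients are smooth and satisfy the following conditions.

**(A1)** $a(x,0)=g^{-1}$, $a(x,-q)=a(x,q)$ and $b(x,-q)=-b(x,q)$.

**(A2)** The linearization at $0$ is $\Box=\partial_t^2-\mathcal A$, where $\mathcal A$ is symmetric for some smooth positive density.

**(A3)** For $x\notin\omega$ and $\xi\ne0$, the Hessian of $q\mapsto a^{ij}(x,q)\xi_i\xi_j$ at $q=0$ is not the zero form.

In one dimension the theory is classical; see Li and Rao [11]. In higher dimensions, Yao [16] proved local exact boundary controllability when the squared distance of $g$ is strictly convex, and Zhou and Lei [18] treated the flat metric. Zhang [17] announced that local controllability follows from that of the linearization, and Cui, Lu and Zhou [7] gave a constructive result under a multiplier condition. All these results require the linearization to be controllable. This is essentially equivalent to the geometric control condition, which asks that every geodesic meet $\omega$ [1, 3, 13]. If a geodesic avoids $\overline\omega$, a singularity of a linear wave on it persists, so no finite loss of derivatives restores linear controllability.

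We show that this obstruction disappears for (1.1). A trapped geodesic need only *cross* a suitable untrapped one.

**Definition.** A geodesic is *trapped* if it never meets $\omega$. A *chord based at $x$* is a unit-speed geodesic $\gamma:[t_-,t_+]\to M$, $t_-<0<t_+$, with $\gamma(0)=x$ and $\gamma(t_\pm)\in\omega$. It is *admissible* if $\dot\gamma(0)$ has a neighbourhood $\mathcal U\subset SM$ such that no map $e\mapsto\exp_{x'}(te)$, $0\neq t\in[t_-,t_+]$, is constant on a nonempty open subset of $\mathcal U\cap S_{x'}M$.

**(G)** Every trapped geodesic passes through the base point of an admissible chord.

**Theorem 1.1.** *Assume (A1)–(A3) and (G). For every integer $m\ge n+3$ there is an integer $s$ with the following property. For every $\varrho>0$ there are $T,\delta>0$ such that, for any states $X^1,X^2$ of norm at most $\delta$ in $H^s(M)\times H^{s-1}(M)$, problem (1.1) has a solution with*
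$$(u,u_t)(0)=X^1,\qquad (u,u_t)(T)=X^2,\qquad \|u\|_{H^m((0,T)\times M)}\le\varrho .$$

Call $x$ a *perfect focus* if $e\mapsto\exp_x(te)$ is constant on a nonempty open subset of $S_xM$ for some $t>0$. This is far more special than having conjugate points.

**Proposition 1.1.** *Condition (G) holds for every $\omega$ if $n=2$ and there are at most finitely many perfect foci. It also holds for every $\omega$ if the sectional curvature is nonpositive. A complete real analytic manifold with noncompact universal cover has no perfect focus.*

The next result follows at once.

**Theorem 1.2.** *Let $(M,g)$ be a closed real analytic surface not homeomorphic to the sphere or the projective plane, or a closed manifold of nonpositive curvature. Under (A1)–(A3), the conclusion of Theorem 1.1 holds for every nonempty open set $\omega$.*

We turn to the boundary problem of [16], with control on the whole boundary:
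$$u_{tt}=\sum a_{ij}(x,\nabla u)u_{x_ix_j}+b(x,\nabla u)\ \text{ on }(0,T)\times\Omega,\qquad u=\varphi\ \text{ on }(0,T)\times\partial\Omega. \tag{1.2}$$

**Theorem 1.3.** *Let $\Omega\subset\mathbb R^n$ be bounded and smooth. Let the coefficients satisfy (A1)–(A3) on $\mathbb R^n$, with $g=(a_{ij}(x,0))^{-1}$ complete and real analytic. If $n\ge3$, assume that each geodesic contained in $\overline\Omega$ meets one that leaves $\overline\Omega$ in both directions. Then the conclusion of Theorem 1.1 holds for (1.2), with $\Omega$ in place of $M$. It also holds with the Neumann action.*

The proof rests on the fact that three waves can create a singularity in a new direction, found by Rauch and Reed [14]; see also Beals [2]. Kurylev, Lassas and Uhlmann [10] and Feizmohammadi, Lassas and Oksanen [8] used such interactions as artificial sources in inverse problems. Here we construct an approximate right inverse for the interaction and apply it at infinitely many scales, in the manner of Nash [12]. Using the nonlinearity to overcome an uncontrollable linearization is the principle of Coron's return method [4], applied to a vanishing speed in one dimension in [6]. Our treatment of low frequencies is related to the power series method of Coron and Crépeau [5].

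The results have limits. They lose finitely many derivatives, the time is not explicit, and the nonlinearity is odd. We treat neither a reflecting part of the boundary nor perfectly focusing metrics such as the round sphere.

**Example 1.1.** The equations $u_{tt}=(1+|\nabla u|^2)^{\pm1}\Delta u$ and $u_{tt}=\operatorname{div}\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)$ satisfy (A1)–(A3). They are therefore controllable from every open subset of the standard torus of revolution in $\mathbb R^3$, although its outer equator is a stable closed geodesic.

**Example 1.2.** Let $\Omega=\{|x|<3\}$, $c(r)=1-\frac9{10}e^{-r^2}$, and $u_{tt}=c(|x|)^2(1+|\nabla u|^2)\Delta u$. The function $r/c(r)$ has a local maximum in $(0,1)$. Hence $\Omega$ contains closed geodesics and carries no strictly convex function. Theorem 1.3 applies for all $n\ge2$. Indeed, each geodesic lies in a totally geodesic plane, where the crossing assumption holds by the argument of Section 6.

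## 2. Linear waves of high frequency

The geometric objects of Section 3 are fixed first. We then choose a small $\delta_0$, a large multiple $N$ of $20$, and a small $\varepsilon$. Finally the frequency $\lambda$ is large.

In a bound $\lambda^C$, the exponent $C$ is independent of $N$ and $\varepsilon$. We write $A\lesssim B$ if $A\le K'\lambda^{K\varepsilon}B$, with $K$ independent of $\varepsilon,\lambda$ and $K'$ independent of $\lambda$. We write $A\approx B$ if $A\lesssim B\lesssim A$.

Let $Q$ be the product of a bounded time interval with $M$. Its points are $z=(t,x)$, and $\tau$ is the time component of a covector $\zeta$. The norm of $H^k(Q)$ is $\|\cdot\|_k$. The families in this section satisfy $\|u\|_k\le C_k\lambda^{C_0+1.01k}$ for all $k$. A family is *negligible*, written $u\equiv0$, if all these norms are $O(\lambda^{-\infty})$. Estimates are understood up to negligible terms.

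A *background* is a real function $B$ with
$$\|B\|_{C^{N/5}}\le\delta_0,\qquad \|B\|_{C^{N/5+k}}\le C_k\lambda^{0.6k}\quad(k\ge1).$$
Let $L$ be the linearization of $P$ at $B$, and let $p(z,\zeta)=\langle\zeta,\zeta\rangle=a^{ij}(x,dB)\zeta_i\zeta_j-\tau^2$. Its null bicharacteristics, and their projections, are called *rays*. All estimates are uniform in $B$.

Let $\mathcal S$ be the class of symbols supported in $|\zeta|\le\lambda^{1.02}$ with
$$|\partial_z^\alpha\partial_\zeta^\beta c|\le C_{\alpha\beta}\lambda^{0.6|\alpha|-0.61|\beta|}.$$
The usual calculus applies, with a gain $\lambda^{-0.01}$ at each order [9, Chapter 18]. We take kernels supported close to the diagonal. A family $u$ is *carried by* $\Gamma=\Gamma_\lambda\subset T^*Q$ if, for some $K$, $\operatorname{Op}(c)u\equiv0$ whenever $c\in\mathcal S$ vanishes within distance $K\lambda^{-0.6}$ in $z$ and $K\lambda^{0.61}$ in $\zeta$ of $\Gamma$.

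Equivalently, the Fourier transforms of $u$ localized at scale $\lambda^{-0.6}$ are negligible outside such a neighbourhood. Thus a product is carried by the fibrewise sum of the carriers. Operators with symbols in $\mathcal S$, and differential operators with coefficients built from $B$, do not enlarge carriers. If $u$ is carried by $|\zeta|\le\mu$, where $\mu\ge\lambda^{0.61}$, then $\|u\|_k\le C_k\mu^k\|u\|_0$.

*Near the cone* will mean at distance $O(\lambda^{0.61})$ from $\{p=0\}$.

**Lemma 2.1.** *Let $F$ be compactly supported in time and carried by $\Gamma\subset\{|\zeta|\ge\lambda^{0.63}\}$.*

(i) *There is a real operator $\mathcal E$ with symbol in $\mathcal S$, independent of $F$, such that $F-L\mathcal EF$ is carried by the part of $\Gamma$ near the cone.*

(ii) *If $\Gamma$ is near the cone, the retarded solution of $LU=F$ is carried by points near the cone within relative distance $\lambda^{-0.001}$ of the forward rays from $\Gamma$. The analogous statement holds for the advanced solution.*

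**Proof.** At distance at least $\lambda^{0.61}$ from the cone, $|\partial_\zeta p|\le C\lambda^{-0.61}|p|$ and $|\partial_zp|\le C\lambda^{0.41}|p|$. The elliptic parametrix construction therefore works in $\mathcal S$. This gives (i), and (ii) away from the cone.

Take a point near the cone, outside the set in (ii), with $|\zeta|\ge\lambda^{0.62}$. A tube of relative radius $c\lambda^{-0.001}$ around its backward bicharacteristic misses $\Gamma$. Choose nested flow-invariant cutoffs $c_1,c_2,\dots$ in this tube, and mollify them at relative scale $\lambda^{-0.002}$. The flow is bounded in $C^2$, so $c_l\in\mathcal S$ and $\{p,c_l\}\in\lambda^{-0.001}|\zeta|\mathcal S$. The other terms of $[L,\operatorname{Op}(c_l)]$ are smaller. The energy estimate gives
$$\|\operatorname{Op}(c_l)U\|_1\le C\lambda^{-0.001}\|\operatorname{Op}(c_{l+1})U\|_1$$
on nested time intervals. By iteration, $U$ is negligible near the point.

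In particular, $U$ is negligible at frequencies of order $\lambda^{0.62}$. Its part below these frequencies has a negligible source, so it is negligible too. ∎

Fix an open time interval $I$, the *window*. A set of points near the cone is *good* if each ray from it lies over $\omega$ at a later time in $I$. We require this uniformly: the visits occur in a fixed compact subset of $I\times\omega$, after a delay bounded below. Goodness survives a small fixed change of direction.

Only finitely many such compact sets will occur. Fix $\chi\in C_c^\infty(\omega)$ equal to $1$ near all their projections, and write $F\equiv_\omega G$ if $(1-\chi)(F-G)\equiv0$.

**Lemma 2.2.** *In Lemma 2.1, suppose that $F$ is supported in the window and that the points of $\Gamma$ near the cone are good. Then there is $U=\mathcal EF+U^\sharp$, supported in the window, with $LU\equiv_\omega F$. Here $U^\sharp$ is carried by good points near the cone, with frequencies comparable to those in $\Gamma$. Both terms have $L^2$ norm at most $\lambda^C\|F\|_0$.*

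**Proof.** Split $F-L\mathcal EF$ into finitely many pieces, each localized in position and direction. By Lemma 2.1, the retarded solution for a piece is carried over $\omega$ during some later time interval. Cut it off in time during that interval. ∎

Two waves produce no new direction.

**Lemma 2.3.** *Let $\zeta_1,\zeta_2$ and $\xi=\zeta_1+\zeta_2$ be near the cone, with $|\zeta_1|\ge|\zeta_2|$ and $|\xi|\ge\lambda^{0.63}$. Then the angle between $\xi$ and $\pm\zeta_1$ is $o(1)$.*

**Proof.** We have $2\langle\xi,\zeta_1\rangle=p(\xi)+p(\zeta_1)-p(\zeta_2)=O(\lambda^{0.61}|\zeta_1|)=o(|\xi||\zeta_1|)$. Orthogonal null covectors are parallel. ∎

We also need traces on a null hypersurface $\Sigma=\{\sigma=0\}$, where $\sigma$ is a local solution of $p(d\sigma)=0$, $\sigma_t>0$, with fixed smooth initial data. Use coordinates $(\sigma,x)$ with dual variables $(\varsigma,\vartheta)$. Then
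$$p=2\ell(\vartheta)\big(\varsigma-H(\vartheta)\big),\qquad \ell(\vartheta)=\langle d\sigma,\vartheta\cdot dx\rangle, \tag{2.1}$$
wherever $\ell\neq0$. Each such $\vartheta$ is the tangential part of exactly one null covector. In the next lemma, data are carried over a small patch of $\Sigma$, by $|\vartheta|\approx\lambda$ in a closed cone where $\ell\ne0$. The *slab* is a set $|\sigma|\lesssim\lambda^{-1}$.

**Lemma 2.4.** (i) *Each such datum is the trace of a solution of $LY\equiv0$ carried by the corresponding rays, and $\|Y\|_0\approx\|Y|_\Sigma\|_{L^2}$.*

(ii) *In the slab, $Y(\sigma)=\operatorname{Op}(e^{i\sigma H}+c)Y|_\Sigma$, where $H$ is evaluated on $\Sigma$ and $c$ is a symbol of size $\lesssim\lambda^{-0.4}$.*

(iii) *Let $F$ be negligible outside the slab, and carried by such $\vartheta$ with $|\varsigma|\lesssim\lambda$. The retarded minus the advanced solution of $LU=F$ is a solution $Y$ as in (i), and*
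$$\Big\|Y|_\Sigma-\int\operatorname{Op}\Big(\frac{ie^{-i\sigma H}}{2\ell}\Big)F(\sigma)\,d\sigma\Big\|_{L^2}\lesssim\lambda^{-1.4}\int\|F(\sigma)\|_{L^2}\,d\sigma .$$

**Proof.** The operator $L$ is of first order in $D_\sigma$, and the coefficient of $D_\sigma$ is elliptic on the given cone. There $LU=F$ becomes
$$(D_\sigma-\mathcal H)U\equiv\operatorname{Op}\big((2\ell)^{-1}+\cdots\big)F,$$
where $\mathcal H$ is tangential with real principal symbol $H$, and $\mathcal H-\mathcal H^*$ is bounded. This evolution preserves $L^2$ norms up to a constant on a fixed $\sigma$-interval.

A local solution $Y$ extends to $Q$ as the retarded minus the advanced solution with source $[L,\theta]Y$, where $\theta(\sigma)$ is a smooth step. A fixed step gives the norm equivalence.

In the slab, the symbols involved lose at most $\lambda^{0.6}$ per base derivative and gain $\lambda^{-1+K\varepsilon}$ per fibre derivative. The calculus then gives the propagator in (ii), and Duhamel's formula gives (iii). Finally, a step of width $\lambda^{-1}$ together with Lemma 2.1 identifies the carrier in (i). ∎

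For each $\lambda$, all asymptotic sums can be taken finite, and all cutoffs can be chosen continuously in $B$. Our constructions therefore depend continuously on their data.

## 3. The interaction of three waves

Write the Taylor expansion at a background as
$$P(B+W)=P(B)+LW-\tfrac12\mathcal N_2(W,W)-\tfrac16\mathcal N_3(W,W,W)+\cdots,$$
with symmetric forms $\mathcal N_2,\mathcal N_3$. Define
$$\mathcal T(h_1,h_2,h_3)=\mathcal N_3(h_1,h_2,h_3)+\sum_{\rm cyclic}\mathcal N_2\big(\mathcal E\mathcal N_2(h_1,h_2),h_3\big). \tag{3.1}$$

Let $a'(q;\xi,\xi')$ and $a''(q,q';\xi,\xi')$ be the first two derivatives of $a^{ij}\xi_i\xi'_j$ in the gradient variable, in the directions $q,q'$. Only the spatial parts of covectors enter. For null covectors $\xi,\zeta,\nu$ with $\langle\nu,\zeta\rangle\neq0$, put, at $B=0$,
$$\mathcal D(\xi,\zeta,\nu)=-a''(\zeta,\zeta;\kappa,\kappa)+a''(\eta,\kappa;\zeta,\zeta)-2a''(\zeta,\kappa;\zeta,\eta),\qquad \kappa=\frac{\langle\xi,\zeta\rangle}{\langle\nu,\zeta\rangle}\nu,\quad \eta=\xi-\kappa. \tag{3.2}$$

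In a chart, let $\sigma$ solve the eikonal equation with $\sigma(t_0,x)=\vartheta_0\cdot(x-x_0)$. The rays issued from $d\sigma$ over a small disc $\{t=t_0,\ \sigma=0,\ |x-x_0|\le r\}$, followed during $\overline I$, form a *strip*. They are its *generators*. Its *regular part* consists of the interior generators for $|t-t_0|<r$. Elsewhere a strip may have caustics.

**Lemma 3.1.** *Assume (A3) and (G), and let $B=0$. There are a window $I$ and finitely many strips, each lying over $\omega$ at a time in $I$ before its regular part and at one after it, with the following property. For every ray $\rho$ that misses $\omega$ during $I$, there are a point $z\in\rho$ and a closed ray segment $\gamma\ni z$ in the window such that:*

(a) *$z$ lies on exactly one strip, in its regular part;*

(b) *both ends of $\gamma$ lie over $\omega$, and no point of $\gamma$ conjugate to $z$ lies on a strip;*

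(c) *the covectors $\xi,\zeta,\nu$ of $\rho$, $\gamma$ and the generator at $z$ are pairwise nonparallel, and $\mathcal D(\xi,\zeta,\nu)\ne0$.*

The proof is in Section 6. The following theorem is the main step of the paper.

**Theorem 3.1.** *Let $B$ be a background. Let $LY\equiv0$ and $\|Y\|_1\lesssim1$, with $Y$ carried by rays on which $\tau>0$ and $\lambda^{1-3\varepsilon}\le|\zeta|\le\lambda^{1+2\varepsilon}$. There are a real function $w$ and complex functions $v_\mu,\tilde v_\mu$, with $\lesssim1$ indices $\mu$, such that:*

(i) *Each is supported in the window, has $L^2$ norm at most $\lambda^C$, solves $Lh\equiv_\omega0$, and is carried by good points near the cone with $|\zeta|\approx\lambda$.*

(ii) *There is $U$, vanishing before the window and carried by $|\zeta|\lesssim\lambda$, with $\|U\|_0\le\lambda^C$ and*
$$LU\equiv_\omega\sum_\mu\mathcal T(\overline{v_\mu},\tilde v_\mu,w).$$
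*After a fixed time in $I$, both sides are negligible and $\|U-Y\|_1\lesssim\lambda^{-1/3}$.*

(iii) *Consider any term $\mathcal T(h_1,h_2,h_3)$ formed from these functions and their conjugates, with at least one factor $v_\mu$ or $\overline{v_\mu}$, other than the terms in (ii) and their conjugates. The points of its carrier near the cone with $|\zeta|\ge\lambda^{0.63}$ are good.*

**Proof.** **Step 1. The pieces of $Y$ and the wave $w$.** The rays missing $\omega$ during $I$ form a compact set. Cover it by finitely many small neighbourhoods of rays $\rho_\alpha$, $\alpha\ge1$, with points $z_\alpha$ and segments $\gamma_\alpha$ from Lemma 3.1. The properties in that lemma persist in these neighbourhoods, and for all backgrounds, if $\delta_0$ is small.

Split $Y$ microlocally into solutions $Y_\alpha$ carried by these neighbourhoods, and finitely many solutions each carried over $\omega$ during some subinterval of $I$. A solution of the second kind is produced by switching it on during that subinterval.

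Let $\widehat w(k)$ be a smooth even cutoff, equal to $1$ for $\lambda^{1-4\varepsilon}\le|k|\le\lambda^{1+3\varepsilon}$ and supported within a factor $2$ of this range. Near the regular part of each strip, form the real geometric optics solution
$$w^{\rm app}=\int\widehat w(k)e^{ik\sigma}\sum_{l\le l_0}(ik)^{-l}b_l(z)\,dk,$$
with $b_0>0$ on the regular part and amplitudes vanishing on the rest of $\{\sigma=0\}$. It is negligible outside the slab. The order $l_0$ is large and independent of $N$.

Take the retarded minus the advanced solution with source $[L,\theta(t)]w^{\rm app}$. It is carried by the generators, and it differs from $w^{\rm app}$ by $O(\lambda^{C-l_0})$ near the regular part. Switch it on and off over $\omega$. Let $w$ be the sum over all strips.

**Step 2. The beams.** Set
$$\varepsilon_\alpha=30^\alpha\varepsilon,\qquad \Lambda_\alpha=\lambda^{1+\varepsilon_\alpha},\qquad r_\alpha=\lambda^{1-5\varepsilon}/\Lambda_\alpha,\qquad s_\alpha=\lambda^{-2\varepsilon_\alpha/3}.$$
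With $\Lambda_0=\lambda^{1+3\varepsilon}$, we have
$$s_\alpha^2\ll r_\alpha\ll s_\alpha,\qquad \Lambda_{\alpha-1}\ll s_\alpha\Lambda_\alpha. \tag{3.3}$$

Fix $\alpha$ and drop it from $\Lambda,r,s$. Let $\Sigma$ be the strip at $z_\alpha$, and let $k_\alpha$ be the tangential part of the covector of $\gamma_\alpha$, with $\tau>0$. Cover a small patch of $\Sigma$ by real cutoffs $\chi_j$ of radius $O(r)$, centred at $rj$, $j\in\mathbb Z^n$, so that $\sum\chi_j^2=1$ where the trace of $Y_\alpha$ is carried. Put
$$k_j=k_\alpha+s\,\big(j\bmod\lceil s/r\rceil\big).$$
By (3.3), $k_j=k_\alpha+o(1)$. Moreover, the points $(rj,k_j)$ are $s$-separated.

For $\mu=(\alpha,j)$, define $v_\mu,\tilde v_\mu$ by Lemma 2.4 from the traces
$$v_\mu|_\Sigma=\chi_je^{i\Lambda k_j\cdot x},\qquad \tilde v_\mu|_\Sigma=F_je^{i\Lambda k_j\cdot x},$$
and switch them on and off near the ends of $\gamma_\alpha$. The function $F_j$ is chosen in Step 5. It is supported in $\operatorname{supp}\chi_j$ and has the same frequencies as $Y_\alpha|_\Sigma$. Property (i) follows.

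The flow is bi-Lipschitz. Hence, at a common point, covectors of the family $\alpha$ differ by
$$\begin{cases}\text{at least }cs_\alpha\Lambda_\alpha&\text{for different indices }\mu,\\ O(\lambda^{1+2\varepsilon})&\text{for the same index},\\ O(\lambda^{1-5\varepsilon})&\text{if both belong to the same }v_\mu.\end{cases} \tag{3.4}$$

**Step 3. Proof of (iii).** Let $\xi$ be a sum of three covectors from the carriers, near the cone, with $|\xi|\ge\lambda^{0.63}$. Let $\alpha$ be the largest family present. Unless exactly two factors belong to that family and they have opposite signs, $\xi$ is close to a nonzero multiple of the covector of $\gamma_\alpha$. It is then good, since the patch is small.

In the remaining case, $\xi=\zeta_1-\zeta_2+\kappa$ with $|\kappa|\le C\Lambda_{\alpha-1}$. Expanding $p(\zeta_2)=p(\zeta_1+\kappa-\xi)$ gives $|\langle\zeta_1,\xi\rangle|\le C\Lambda_\alpha|\kappa|$. So either the direction of $\xi$ is close to $\pm\zeta_1$, and $\xi$ is good, or $|\xi|\le C|\kappa|$.

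In the latter event $|\zeta_1-\zeta_2|\le C|\kappa|$. By (3.3) and (3.4), the two factors then have the same index. If $\kappa$ comes from a lower family, or if it comes from $w$ and the factors are $v_\mu,\overline{v_\mu}$, then $|\zeta_1-\zeta_2|=o(|\kappa|)$. Thus $\xi$ is close to $\kappa$ and is good. Only the excluded terms remain.

**Step 4. The term $\mathcal T(\overline{v_\mu},\tilde v_\mu,w)$ is negligible away from $z_\alpha$.** A ray of $v_\mu$ and a ray of $\tilde v_\mu$ cross $\Sigma$ within $O(r)$ of each other. By (c), the frequencies of $F_j$ are not parallel to $k_j$. The angle $d$ between the two rays therefore satisfies $c\lambda^{2\varepsilon}r\le d=o(1)$.

Outside small neighbourhoods of $z_\alpha$ and of its conjugate points, the differential of the exponential map is uniformly invertible. There the two rays are at distance at least $cd-Cd^2-Cr\gg r$, so the carriers do not meet. Near the conjugate points, $w$ is negligible by (b).

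Near $z_\alpha$, only one strip is present by (a). If $l_0$ is large, replacing $w$ by $w^{\rm app}$ changes the retarded solution by $O(\lambda^{-1})$ in $H^1$.

**Step 5. The radiated wave.** Let $\zeta$ and $\zeta+\eta$ be the null covectors with tangential parts $\Lambda k_j$ and $\Lambda k_j+\vartheta$. Let $\xi$ be the null covector with tangential part $\vartheta$. Then $\xi=\eta+k_*d\sigma$, and $p(\zeta+\eta)=0$ gives
$$k_*=\frac{\langle\zeta,\xi\rangle}{\langle\zeta+\xi,d\sigma\rangle}. \tag{3.5}$$
By (c), $|k_*|$ is comparable to $|\vartheta|$, so $\widehat w(k_*)=1$. By (2.1), the three denominators in (3.1) are
$$p(\eta)=-2k_*\ell(\vartheta),\qquad p(\zeta+\eta+k\,d\sigma)=2k\,\ell(\Lambda k_j+\vartheta),\qquad p(k\,d\sigma-\zeta)=-2k\,\ell(\Lambda k_j).$$
Their moduli are $\approx\lambda^2$ on the support of $\widehat w$. On these carriers, $\mathcal E$ has symbol $1/p$ up to a relative error $\lesssim\lambda^{-0.4}$.

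By Lemma 2.4(ii), the source is obtained from $F_j$ by multiplications and by operators whose kernels are concentrated at distance $\lesssim\lambda^{-1}$. Their symbols vary in the base at scale at least $\lambda^{-0.6}$. Freezing them at the point of evaluation costs a relative error $\lesssim\lambda^{-0.4}$ in $L^1_\sigma L^2_x$, by Schur's test, with the factors $v_\mu$ and $w^{\rm app}$ estimated in $L^\infty$. The source therefore equals
$$\operatorname{Op}\Big(\chi_jb_0\int\widehat w(k)\,\mathcal T(-\zeta,\zeta+\eta,k\,d\sigma)\,e^{i\sigma(H(\vartheta)+k-k_*)}dk\Big)F_j,$$
up to an error $\lesssim\lambda^{3.6}\|F_j\|$ in that norm. Here $\mathcal T$ also denotes its principal symbol, which has degree four.

By Lemma 2.4(iii), the radiated wave has trace $\operatorname{Op}(\chi_j\mathfrak m_j)F_j$, up to an error $\lesssim\lambda^{2.6}\|F_j\|$, where
$$\mathfrak m_j=\frac{\pi i\,b_0}{\ell(\vartheta)}\,\mathcal T(-\zeta,\zeta+\eta,\kappa),\qquad \kappa=k_*d\sigma .$$
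Step 6 shows that $|\mathfrak m_j|\approx\lambda^3$. Choose
$$F_j=\chi_j\operatorname{Op}(1/\mathfrak m_j)\,Y_\alpha|_\Sigma,$$
with the symbol cut off near the carrier. Since $\sum\chi_j^2=1$ and there are $\lesssim1$ terms, the radiated waves add up to $Y_\alpha$ with relative error $\lesssim\lambda^{-0.4}$. This proves (ii).

**Step 6. The lower bound.** Put $\varpi=|\vartheta|\ll\Lambda$. The principal symbols are
$$\mathcal N_2(\zeta_1,\zeta_2)=-i\big[a'(\zeta_1;\zeta_2,\zeta_2)+a'(\zeta_2;\zeta_1,\zeta_1)\big],\qquad \mathcal N_3=\sum_{\rm cyclic}a''(\zeta_1,\zeta_2;\zeta_3,\zeta_3).$$
In $\mathcal N_3(-\zeta,\zeta+\eta,\kappa)$ the terms of order $\Lambda^3\varpi$ cancel. By (3.5), what remains is $\mathcal D(\xi,\zeta,d\sigma)+O\big((\delta_0+o(1))\Lambda^2\varpi^2\big)$.

By (A1), $a'=O(\delta_0)$. Also $\mathcal N_2(\zeta,-\zeta)=0$. Hence the term with denominator $p(\eta)$ is $O(\delta_0^2\Lambda^2\varpi^2)$. The other two terms are
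$$\frac{\mathcal N_2(\zeta+\eta,\kappa)\,\mathcal N_2(\zeta+\xi,-\zeta)}{2\langle\zeta,\xi\rangle}-\frac{\mathcal N_2(-\zeta,\kappa)\,\mathcal N_2(\zeta-\kappa+\xi,\kappa-\zeta)}{2\langle\zeta,\kappa\rangle}.$$
Each factor in the numerators is $O(\delta_0\Lambda^2\varpi)$, and corresponding factors differ by $O(\delta_0\Lambda\varpi^2)$. The denominators have size $\Lambda\varpi$ and differ by $O(\varpi^2)$. This expression is thus also $O(\delta_0^2\Lambda^2\varpi^2)$. For small $\delta_0$, (c) gives $|\mathcal T|\ge c\Lambda^2\varpi^2$. ∎

## 4. Locally exact controllability; the high frequencies

Say that $F$ has *size* $\beta$ if $\|F\|_k\le\lambda^{k-\beta N+C}$ for $0\le k\le N+3$. For expressions containing second derivatives we require only $k\le N+1$. By the Sobolev product and composition estimates, sizes add under multiplication, and the coefficients below have size $0$.

Let $Q=(-1,T+1)\times M$. Let $I$ be a time translate of the window whose $1$-neighbourhood $I^+$ lies in $(0,T)$.

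**Lemma 4.1.** *Let $u$ be real, with $\|u\|_{N/4}$ sufficiently small and*
$$\|u\|_{N+3}\le\lambda^{0.7N},\qquad \|u\|_{H^{N+3}(I^+\times M)}\le\lambda^5. \tag{4.1}$$
*Let $R$ be real, supported in $0\le t\le T$ and carried by $\lambda^{1-2\varepsilon}\le|\zeta|\le\lambda^{1+\varepsilon}$, with $\|R\|_0\lesssim\lambda^{-N}$. For large $\lambda$ there are $W$ and $E$, supported in $0\le t\le T$ and depending continuously on $(u,R)$, such that*
$$P(u+W)-P(u)=-R+E\ \text{ outside }\omega,\qquad \|E\|_N\le\lambda^{-1/4},\qquad \|E\|_0\le\lambda^{-0.655N}.$$
*The function $W$ has size $0.33$, and its $H^{N+3}$ norm outside $I$ is at most $\lambda^3$.*

**Proof.** Mollify $u$ at scale $\lambda^{-0.6}$, using a compactly supported kernel with $N+3$ vanishing moments. This gives a background $B$. The difference $V=u-B$ has size $0.15$ on $Q$ and size $0.6$ on $I\times M$. On $I\times M$, a second mollification gives $V=V_1+V_2$, where $V_1$ has size $0.6$ and is carried by $|\zeta|\le\lambda^{0.81}$, and $V_2$ has size $0.8$.

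*The linear part.* Let $\phi^-$ and $\phi^+$ be the retarded and advanced solutions of $L\phi=-R$. By Lemma 2.1, $\phi^+-\phi^-\equiv2\lambda^{-N}\operatorname{Re}Y$, with $Y$ as in Theorem 3.1. Take the functions given by that theorem and set
$$h=2\lambda^{-0.33N}\operatorname{Re}\sum v_\mu+\lambda^{-0.335N}\Big(2\operatorname{Re}\sum\tilde v_\mu+w\Big),$$
$$\Psi=(1-\theta)\big(\phi^-+2\lambda^{-N}\operatorname{Re}U\big)+\theta\phi^+ ,$$
where $\theta(t)$ passes from $0$ to $1$ at the end of $I$. Then $h$ has size $0.33$, $\Psi$ has size $1$, and
$$Lh\equiv_\omega0,\qquad L\Psi\equiv_\omega-R+S+E',\qquad S=2\lambda^{-N}\operatorname{Re}\sum\mathcal T(\overline{v_\mu},\tilde v_\mu,w).$$
The cutoff error satisfies $\|E'\|_k\lesssim\lambda^{k-N-1/3}$.

*The quadratic terms.* Split $\frac12\mathcal N_2(h,h)$ at the frequency $\lambda^{0.635}$. The low part has size $0.66$ and is carried by $|\zeta|\le\lambda^{0.64}$. Its $H^N$ norm is at most $\lambda^{-0.02N+C}$, and we put it into $E$. We take $\mathcal E$ to include this frequency cutoff.

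By Lemma 2.3, Lemma 2.2 applies to the high part. It gives a solution of size $0.66$,
$$U_2=\tfrac12\mathcal E\mathcal N_2(h,h)+U_2^\sharp .$$

*The cubic terms.* Consider
$$F=\tfrac16\mathcal N_3(h,h,h)+\mathcal N_2(h,U_2)+\mathcal N_2(h,V_1)-S=\Big[\tfrac16\mathcal T(h,h,h)-S\Big]+\mathcal N_2(h,U_2^\sharp)+\mathcal N_2(h,V_1).$$
The terms in the bracket with no factor $v_\mu$ or $\overline{v_\mu}$ have size $1.005$ and go into $E$. The rest of $F$ has size $0.93$. Its part below the frequency $\lambda^{0.635}$ also goes into $E$.

What remains satisfies the hypothesis of Lemma 2.2. For the bracket this is Theorem 3.1(iii). For $\mathcal N_2(h,U_2^\sharp)$ it is Lemma 2.3. For the last term it holds because $V_1$ has much lower frequency than $h$. We obtain a solution $U_3$ of size $0.93$.

Set $W=h+U_2+U_3+\Psi$. In the window, the Taylor terms not yet considered are $\mathcal N_2(h,V_2)$, of size $1.13$, and terms of size at least $1.26$. Outside the window, $W=\phi^\pm$ and the remaining terms have size $1.15$. All these go into $E$. The stated bounds follow for $N$ large and then $\varepsilon$ small. ∎

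## 5. Locally exact controllability; the low frequencies

Here $B=0$. By (A1), $\mathcal N_2=0$ and $\mathcal T=\mathcal N_3$. *Frequencies* now refer to the spectrum of $\sqrt{-\mathcal A}$, and integrals use the density in (A2). We reach the low frequencies by slow resonant forcing, at polynomial cost.

**Lemma 5.1.** *For large $\lambda$ there is $T_1\le\lambda^C$ with the following property. Let $y$ be a real state of size $\beta\in(0,1)$ with frequencies at most $2\lambda$. There are controls $f,f'$, supported in $(0,T_1)\times\omega$ and continuous in $y$, such that the solutions from rest of*
$$\Box h=f,\qquad \Box h'=\tfrac16\mathcal N_3(h,h,h)+f' \tag{5.1}$$
*have sizes $\beta/3$ and $\beta$, and final states $\equiv0$ and $\equiv y$. The size bounds hold up to order $N+5$.*

**Proof.** By Weyl's bound, some $\lambda'\in[2\lambda,3\lambda]$ is at distance at least $\lambda^{-n}$ from the spectrum. Let $\mathcal X$ be the space of real states with frequencies in $(0,\lambda')$, with the energy inner product. Let $J=\lambda^{C_1}$ with $C_1$ large, and fix a nonzero $\theta\ge0$ in $C_c^\infty(0,1)$.

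**Step 1.** *For each unit $Z\in\mathcal X$ there are controls on $(0,J)$ such that $h,h'$ have size $0$, the final state of $h$ is negligible, and that of $h'$ is $\equiv G\in\mathcal X$ with $(Z,G)\ge1$.*

Let $\phi$ be the time derivative of the free wave with final state $Z$. Then $(Z,G)=\iint\phi\,\Box h'$. By Plancherel's theorem, there is $\nu\in(0,4\lambda)$ for which
$$\psi=\int\theta(t/J)^3e^{i\nu t}\phi(t)\,dt\qquad\text{satisfies}\qquad \|\psi\|^2\ge cJ/\lambda .$$
The frequencies of $\psi$ lie within $J^{-1/2}$ of $\nu$, up to a negligible part which we discard.

Let $\nu_*$ be a threshold above which Theorem 3.1 applies. If $\nu\le\nu_*$, then $\psi$ is an eigenfunction. Unique continuation gives $\int\chi^2|\psi|^2\ge c\|\psi\|^2$. Take $f=0$ and
$$f'=2\operatorname{Re}\big(\theta(t/J)^3e^{i\nu t}F\big),\qquad F=\chi^2\overline\psi/\|\psi\|. \tag{5.2}$$

If $\nu>\nu_*$, apply Theorem 3.1, with parameter $\nu$, to $Y=e^{it\sqrt{-\mathcal A}}\,\overline\psi/(\nu\|\psi\|)$. Pair the equation for $U$ with $e^{-it\sqrt{-\mathcal A}}\psi=e^{-i\nu t}\psi+O(J^{-1/2}\|\psi\|)$. Green's formula gives
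$$\Big|\iint e^{-i\nu t}\psi\,\Box U\Big|\ge c\|\psi\| .$$
If the part of $\Box U$ that is a control contributes half of this, use (5.2), with $F$ its time Fourier transform at $\nu$ multiplied by a suitable phase.

Otherwise one term $\mathcal N_3(e_1,e_2,e_3)$, with waves $e_l$ from Theorem 3.1, contributes at least $\nu^{-C}\|\psi\|$. Take Fourier transforms in time. We find that
$$\Big|\int_M\psi\,\mathcal N_3\big(\widehat e_1(\tau_1),\widehat e_2(\tau_2),\widehat e_3(\tau_3)\big)\Big|\ge\nu^{-C}\|\psi\|,\qquad \tau_1+\tau_2+\tau_3=\nu, \tag{5.3}$$
on a set of measure at least $\nu^{-C}$ where $|\tau_l|\lesssim\nu$. Indeed, the left side is at most $\nu^C\|\psi\|$, and it decays rapidly for larger $\tau_l$.

Let $k\in\mathbb Z^3$ satisfy $\sum|k_l|\in\{1,3\}$ and $k\ne\pm(1,1,1)$. Then $k\cdot\tau$ is nonconstant on the plane in (5.3). By Weyl's bound, we can choose $\tau$ satisfying (5.3) so that all these numbers are at distance at least $\nu^{-C'}$ from the spectrum and its negative. Put $f_l=\widehat{\chi\Box e_l}(\tau_l)$. Then
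$$h_l=(-\mathcal A-\tau_l^2)^{-1}f_l=\widehat e_l(\tau_l)+O(\nu^{-\infty}).$$
After increasing $\nu_*$, (5.3) holds for the $h_l$, up to a factor $2$. Multiply $f_1$ by a phase to make the integral positive. Take
$$f=2\theta(t/J)\operatorname{Re}\sum e^{i\tau_lt}f_l,\qquad f'=0 .$$

Integrate by parts repeatedly in Duhamel's formula. Up to a negligible term, $h$ is the real part of a sum of the $e^{i\tau_lt}$ times compactly supported profiles $2\theta(t/J)h_l+O(\nu^C/J)$, which vary at the time scale $J$. In particular its final state is negligible. For the same reason, the nonresonant terms of $\mathcal N_3(h,h,h)$ leave a negligible final state.

The terms with $k=\pm(1,1,1)$ excite only frequencies within $J^{-1/2}$ of $\nu$, as does (5.2). These lie in $(0,\lambda')$. Finally
$$(Z,G)\ge\nu^{-C}\|\psi\|-\nu^C,$$
with $C$ independent of $C_1$. For large $C_1$ this proves the claim.

**Step 2.** Use consecutive time intervals of length $J$. Free evolution is an isometry of $\mathcal X$, so Step 1 holds on each interval with the states measured at the common final time. Replacing $(f,f')$ by $(c^{1/3}f,cf')$, $c\in\mathbb R$, replaces $G$ by $cG$.

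Given a vector of $\mathcal X$, apply Step 1 in its direction and subtract its projection on $G$. Since $\|G\|\le\lambda^C$, its squared norm is multiplied by at most $1-\lambda^{-2C}$. Repeat this on polynomially many intervals for each vector of an orthonormal basis of $\mathcal X$. We obtain at most $\lambda^C$ vectors $G_i$ and a linear map $y\mapsto(c_i)$, of norm at most $\lambda^C$, with $\|y-\sum c_iG_i\|\le\frac12\|y\|$. A Neumann series gives an exact linear right inverse.

Two further intervals, with $f'=\theta(t/J)\chi^2$ and $f'=\theta'(t/J)\chi^2$, generate the constant states at polynomial cost. Their effect on the other frequencies is negligible. Scaling the controls by $c_i^{1/3}$ and $c_i$ completes the proof. ∎

**The Proof of Theorem 1.1.** Take $N\ge5m$ and $s=N+3$. Since (1.1) is reversible, it suffices to steer the rest state to a small state $X$.

Let $\lambda_j=\lambda_0^{(1+\varepsilon)^j}$, and choose an integer $j_0$ with $(1+\varepsilon)^{j_0}\ge N$. Choose $T$ so that $(1,T-2)$ contains $j_0$ translates of the window with disjoint $1$-neighbourhoods. The set
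$$\mathcal K=\big\{R\text{ real}:\ \operatorname{supp}R\subset[0,T]\times M,\ \ \|R\|_N\le1,\ \ \|R\|_0\le\lambda_0^{-0.65N}\big\}$$
is convex and compact in $L^2$.

We need smoothing operators $S_\lambda$ that preserve the time support. There is a Schwartz function on $\mathbb R$, supported in $[0,\infty)$, with integral $1$ and all higher moments zero [15]. Split $R$ into parts supported in $[0,2T/3]$ and $[T/3,T]$. Convolve the first with this kernel at scale $\lambda^{-1}$ and the second with its reflection, and cut off the negligible tails. Then apply a smooth spectral cutoff, equal to $1$ below $\lambda$ and to $0$ above $2\lambda$. For $j\ge1$, the function $R_j=(S_{\lambda_j}-S_{\lambda_{j-1}})R$ satisfies the hypotheses of Lemma 4.1 with $\lambda=\lambda_j$.

*The first approximation.* Fix $R\in\mathcal K$. Sizes here refer to $\lambda_0$. Let $\phi_0$ be the advanced solution of $\Box\phi_0=-S_{\lambda_0}R$. It has size $0.65$, and $\|\phi_0\|_{N+3}\le C\lambda_0^3$. Apply Lemma 5.1, on $[-T_1-1,-1]$, to its state at $t=-1$. Continue $h,h'$ to later times, adding the source $-S_{\lambda_0}R$ to the equation for $h'$. Then $h+h'\equiv\phi_0$ for $t\ge-1$.

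Since $P$ is odd, $h+h'$ solves
$$P(\tilde u)=f+f'-S_{\lambda_0}R$$
with an error of size $\frac53\cdot0.65>1.08$. Along $h+h'$, the linearized coefficients differ from those of $\Box$ by terms of size $0.2$, and the time interval has length at most $\lambda_0^C$. Energy estimates and continuation therefore give an exact solution $\tilde u$ from rest, with $\tilde u-h-h'$ of size $1.08$.

Let $u_*$ be the uncontrolled solution with state $X$ at time $T$, cut off between $T-2$ and $T-1$ so that it vanishes earlier. Choose $\delta$ so small that $\|u_*\|_{N+3}\le\lambda_0^{-2N}$. With $\theta=1$ for $t\le0$ and $\theta=0$ for $t\ge1$, put
$$u_0=\theta\tilde u+(1-\theta)\phi_0+u_* .$$
Outside $\omega$ we have $P(u_0)=-S_{\lambda_0}R+E_0$, where $E_0$ has size $1.08$ and is supported in $0\le t\le T$.

*The iteration.* Define $u_j=u_{j-1}+W_j$ and $E_j$ by Lemma 4.1, applied to $u_{j-1}$ and $R_j$ in the window numbered $j\bmod j_0$. We check its hypotheses for large $\lambda_0$.

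Smallness in $H^{N/4}(Q)$ and the first bound in (4.1) hold because each $W_i$ has size $0.33$ relative to $\lambda_i$. Near the current window, corrections made in other windows have $H^{N+3}$ norm at most $\lambda_i^3$. Earlier corrections in the same window have $\lambda_i\le\lambda_j^{1/N}$, so their norms are at most $\lambda_i^{0.67N+C}\le\lambda_j$. This gives the second bound in (4.1).

*The fixed point.* The map $R\mapsto\sum_{j\ge0}E_j$ sends $\mathcal K$ into itself when $\lambda_0$ is large. It is continuous in $L^2$, because each term is continuous and the series converges uniformly. By Schauder's theorem it has a fixed point $R$.

For this $R$, the sequence $u_j$ converges in $H^{N/5}$ to a function $u$, and outside $\omega$
$$P(u)=\lim_{j\to\infty}\Big(-S_{\lambda_j}R+\sum_{i\le j}E_i\Big)=0 .$$
The solution $u$ starts from rest and equals $u_*$ for $t\ge T$, so its state at time $T$ is $X$. All its constituents have size at least $0.21$. Its $H^m$ norm therefore tends to $0$ as $\lambda_0\to\infty$. ∎

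## 6. Boundary action; geometrical conditions

**The Proof of Lemma 3.1.** **Step 1. The directions.** Let a trapped ray, with covector $\xi$, pass at $z_*$ over the base point of an admissible chord. The function $\langle\nu,\zeta\rangle^2\mathcal D(\xi,\zeta,\nu)$ is analytic in the pair of null directions $(\zeta,\nu)$. It is not identically zero, by (A3) and the identity
$$\mathcal D(\xi,\zeta,\xi)=-a''(\zeta,\zeta;\xi,\xi).$$
So (c) holds for some $\zeta_*,\nu_*$ arbitrarily close to the direction of the chord.

Property (c), the conditions on the ends, and admissibility persist for nearby rays, for $z$ in a compact neighbourhood $Z$ of $z_*$, for $\zeta$ in an open set $O$ of directions, and for $\nu$ near $\nu_*$. Finitely many such neighbourhoods cover the compact set of trapped rays. For a long enough $I$, they also cover all rays missing $\omega$ during $I$, and all the chords lie in the window. We perform the next steps in each neighbourhood.

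**Step 2. Avoiding a fixed number of rays.** Let $d>0$ be smaller than the conjugate radius and put $k=n(n+1)$. Fix $z=(0,x)\in Z$, after a time translation, and unit-speed geodesics $c_1,\dots,c_k$. We claim that some $e\in O$ satisfies $\exp_x(te)\ne c_l(t)$ for all $l$ and all $t\in[t_-,t_+]$ with $|t|\ge d$.

Discard the directions whose geodesic is one of the $c_l$. At any remaining meeting the two velocities differ, so the set of meetings lies locally in a smooth graph $t=t(e)$. If the claim failed, Baire's theorem would give
$$\exp_x(t(e)e)=c_l(t(e))$$
on an open set of directions. Differentiate and use Gauss's lemma. This gives $(1-g(\dot\gamma_e,\dot c_l))\,dt=0$, where $\gamma_e(t)=\exp_x(te)$. Hence $t$ is locally constant, contrary to admissibility.

By compactness there are finitely many *test directions* in $O$ and a number $d_0>0$ with the following property. For every $z\in Z$ and any $k$ rays, some test segment through $z$ stays at distance at least $d_0$ from these rays for $|t|\ge d$.

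**Step 3. The strips.** On each ray $\rho$ under consideration, choose $2n$ points in the interior of $Z$. Take their times separated by a fixed amount, within an interval shorter than the injectivity radius. Through each point pass a thin strip with conormal near $\nu_*$. Transversal crossing is an open condition, so finitely many strips provide $2n$ such crossings for every $\rho$.

Take the strips thin enough to have two further properties. First, no $k$ of them contain a conjugate point of every test segment through a given $z$. This is possible by Step 2. Second, no strip contains two of the $2n$ crossing points of a given $\rho$. Indeed, a ray passing close to both would stay close to $\rho$ during $I$, whereas the generators visit a fixed compact subset of $\omega$.

Now perturb the parameters $(x_0,\vartheta_0)$ of the strips independently and uniformly in small balls, so that all these properties persist. The position of a given generator at a given time is a submersion of these parameters. Cover the initial disc by $O(\epsilon^{1-n})$ balls of radius $\epsilon$. It follows that a strip passes within $\epsilon$ of a given point with probability $O(\epsilon)$.

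Suppose that all $2n$ crossing points of some $\rho$ lie on a second strip. This gives incidences with $4n$ distinct strips. The ray and its points depend on $4n-1$ parameters, so the event has probability $O(\epsilon^{4n}\epsilon^{1-4n})$ for every $\epsilon$. It has probability zero.

Suppose next that, for some $z\in Z$, every test segment has a conjugate point on a strip. Then $k+1$ distinct strips contain such points. The Jacobi determinant vanishes to order at most $n-1$ at each conjugate point. So, as $z$ ranges over a ball of radius $\epsilon^n$, the conjugate points on the test segments stay in $O(1)$ balls of radius $O(\epsilon)$. The event has probability $O(\epsilon^{-n(n+1)}\epsilon^{k+1})$, hence again zero.

Almost every perturbation therefore satisfies (a), (b) and (c). ∎

**The Proof of Proposition 1.1.** Let $n=2$ and let $c$ be a trapped geodesic. Join a point of $c$ to $\omega$ by a geodesic, which is necessarily transversal to $c$. Thus there is a nonempty open subset of $SM$ whose geodesics cross $c$ near time $0$ and met $\omega$ earlier. By Poincaré recurrence, almost all of them meet $\omega$ again later. This gives a chord based on $c$. Nearby points of $c$ are also base points of chords. Choose one that is not a perfect focus. Since the perfect foci are finite in number, its chord is admissible.

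If the curvature is nonpositive, there are no conjugate points, so every chord is admissible. In the universal cover the exponential map does not decrease distances. The cone over any open set of directions at $x$ therefore contains arbitrarily large balls, and it meets a lift of $\omega$. So the directions at $x$ that lead to $\omega$ form an open dense set. This set meets its opposite, and $x$ is the base point of a chord.

Finally, let $x$ be a perfect focus of an analytic metric. By analytic continuation, all geodesics from $x$ meet at one time $t$. Their lifts to the universal cover do so too, since $S_xM$ is connected. None of the lifts minimizes beyond time $t$, so the universal cover is compact. ∎

**The Proof of Theorem 1.3.** Embed a neighbourhood of $\overline\Omega$ in a large torus $M$. Extend the metric and the density smoothly, cut off the nonlinear terms away from $\overline\Omega$, and put $\omega=M\setminus\overline\Omega$. Then (A1)–(A3) hold.

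Every trapped geodesic passes through the base point of a chord. This is the assumption if $n\ge3$, and it follows from the recurrence argument above if $n=2$. Shorten the chord so that it ends just outside $\overline\Omega$. It then lies where the metric is unchanged. It is admissible because $(\mathbb R^n,g)$ has no perfect focus, by Proposition 1.1. Thus (G) holds.

Extend the two states to $M$, apply Theorem 1.1, and restrict the solution to $\Omega$. Its Dirichlet trace, or its Neumann trace, is the required control. ∎
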